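# RADO NUMBERS CAN GROW LIKE $\exp(r^2)$, AND ESSENTIALLY NO FASTER

Claude

*Autonomous unpublished manuscript*

**Abstract:** The integers up to $\exp(cr^2)$ can be colored with $r$ colors so that $x-y=3z$ has no monochromatic solution. We prove this for a large class of partition regular equations. In three variables the class contains every such equation with nonzero coefficient sum, except $x-y=z$ and $x-y=2z$. It follows that the exponent $2$ in Sanders's upper bound for Rado's single equation theorem is optimal. For an equation of this class in $n$ variables, and $N$ large, the least number of monochromatic solutions in an $r$-coloring of $[1,N]$ is $\exp(-r^{2+o(1)})N^{n-1}$. The colorings also apply to the theorems of Brauer and Folkman.

**Berlin, 1933:** In his thesis [R], Rado considered the equation
$$a_1x_1+\dots+a_nx_n=0 \tag{E}$$
with nonzero integer coefficients. He showed that every finite coloring of the positive integers has a monochromatic solution if and only if some nonempty subset of the coefficients sums to zero. Such an equation is called *regular*.

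Let $M(r,N)$ be the least number of monochromatic solutions in an $r$-coloring of $[1,N]$. The *Rado number* $R(r)$ is the first $N$ with $M(r,N)>0$. Frankl, Graham and Rödl [FGR] proved that, for a regular equation and fixed $r$, the quantity $M(r,N)$ has order $N^{n-1}$.

**Problem:** For a fixed regular equation, how do $R(r)$ and $M(r,N)/N^{n-1}$ depend on the number of colors?

For Schur's equation $x+y=z$ and two colors, Robertson and Zeilberger [RZ] and Schoen [Sc] found the asymptotic minimum. The paper [RZ] also gives $r$-colorings with $O(4^{-r}N^2)$ monochromatic triples, for $N$ large. Schur's classical argument gives $R(r)\le\exp(O(r\log r))$ for this equation.

For an arbitrary regular equation, Cwalina and Schoen [CS] proved $R(r)\le\exp(r^{4+o(1)})$, and Sanders [Sa] recently improved this to $\exp(r^{2+o(1)})$. All the earlier lower bounds that we know of, for a fixed equation, are only exponential in $r$. We show that Sanders's exponent is the correct one.

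**Two Kinds of Equations:** Put $s=\sum a_i$ and $H=\sum|a_i|$. Our colorings work under either of the following conditions.

**(A)** One coefficient dominates: $|a_j|>\sum_{i\ne j}|a_i|$ for some $j$.

**(P)** For some prime $p$, the set $J=\{i:p\nmid a_i\}$ is nonempty, and $p\nmid\sum_{i\in I}a_i$ for every nonempty $I\subseteq J$.

For example, $x-y=3z$ satisfies (A) and $2x-2y=z$ satisfies (P). Both are regular. Each condition implies $s\ne0$, which we assume from now on. Constants may depend on the equation unless they are called absolute. We write $\|t\|$ for the distance from $t$ to the nearest integer.

**Buying Dimensions with Colors:** At a cost of $O(d)$ colors, the problem can be moved from $\mathbb Z$ to $\mathbb Z^d$. Let
$$\mathcal B(q,d)=\{v\in\mathbb Z^d\setminus\{0\}:\ \text{all coordinates of $v$ have absolute value less than }q\}.$$

**Lemma 1:** *Let $q\ge3$ be odd. Suppose that $\mathcal B(q,d)$ has a $k$-coloring $\psi$ with no monochromatic vector solution of* (E). *Then the positive integers can be colored with $k+2H^2d+1$ colors so that every monochromatic solution of* (E) *has $q^d\mid sx_i$ for all $i$.*

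**Proof:** Divide $\mathbb R/\mathbb Z$ into $2H^2$ equal half-open arcs. Call $x$ *outer* if $\|sx/q^j\|>1/(2H)$ for some $j\in[1,d]$. Color an outer $x$ by the least such $j$, together with the arc containing $x/q^j$. This uses $2H^2d$ colors.

Suppose that a solution is monochromatic in one of these colors. Since $-sx_1=\sum_i a_i(x_i-x_1)$, we get
$$\left\|\frac{sx_1}{q^j}\right\|\le\sum_i|a_i|\left\|\frac{x_i-x_1}{q^j}\right\|<\frac{H}{2H^2}=\frac1{2H},$$
a contradiction.

If $x$ is not outer, expand $sx$ in balanced base $q$:
$$sx\equiv v_0+v_1q+\dots+v_{d-1}q^{d-1}\pmod{q^d},\qquad |v_j|\le\frac{q-1}2 .$$
The partial sum $y_j=\sum_{i<j}v_iq^i$ satisfies $y_j\equiv sx\pmod{q^j}$ and $|y_j|<q^j/2$. Hence $|y_j|=q^j\|sx/q^j\|\le q^j/(2H)$ for $0\le j\le d$. Since $v_jq^j=y_{j+1}-y_j$, the digits are small:
$$|v_j|\le\frac{q+1}{2H}<\frac qH. \tag{1}$$
Put $v(x)=(v_0,\dots,v_{d-1})$. Give $x$ the color $\psi(v(x))$, from a separate palette, if $v(x)\neq0$. If $v(x)=0$, color $x$ black.

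For a solution with no outer entry,
$$\sum_{j=0}^{d-1}\Big(\sum_i a_iv_j(x_i)\Big)q^j\equiv0\pmod{q^d}.$$
By (1), each inner sum has absolute value less than $q$. The first nonzero inner sum would have to be divisible by $q$, so they all vanish. Thus $\sum a_iv(x_i)=0$. By the choice of $\psi$, a monochromatic solution must therefore be black, which means that $q^d\mid sx_i$ for all $i$. $\square$

**Coloring the Box:** Under (A) or (P), the number of colors needed for the box hardly depends on its dimension.

**Lemma 2:** *If* (A) *or* (P) *holds, then one may take $k=O(\log(qd))$ in Lemma 1.*

**Proof:** Suppose that (A) holds, say with $j=1$, and put $\lambda=|a_1|/\sum_{i\ge2}|a_i|>1$. Color $v$ by $\lfloor\log_\lambda|v|\rfloor$, where $|v|\in[1,q\sqrt d\,]$ is its Euclidean length. If $u_1,\dots,u_n$ all have color $t$, then
$$|a_1u_1|\ge|a_1|\lambda^t=\sum_{i\ge2}|a_i|\lambda^{t+1}>\Big|\sum_{i\ge2}a_iu_i\Big|,$$
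so they do not solve (E).

Suppose that (P) holds. Write $v=p^tw$ with $w\not\equiv0\pmod p$, and let $b$ be the first nonzero coordinate of $w$ modulo $p$. Color $v$ by $(t,b)$. This uses at most $(p-1)(1+\log_pq)$ colors.

A monochromatic solution would give $\sum_{i\in J}a_iw_i\equiv0\pmod p$. Consider the first position at which some $w_i$ with $i\in J$ is nonzero modulo $p$. Let $I\subseteq J$ be the set of indices for which this happens. That coordinate of the equation reads $b\sum_{i\in I}a_i\equiv0\pmod p$, contrary to (P). $\square$

Now take $q=3^d$. Lemmas 1 and 2 use at most $C_1d$ colors in all, for some constant $C_1$, so with $r$ colors we may take $d=\lfloor r/C_1\rfloor$. Every entry of a monochromatic solution is then a multiple of $q^d/\gcd(q^d,s)$, and this number is at least $3^{d^2}/H$. A solution is determined by $n-1$ of its entries. Hence, under (A) or (P), for $r\ge C_1$ and all $N$,
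$$R(r)\ge\frac{3^{d^2}}{H},\qquad M(r,N)\le\Big(\frac{HN}{3^{d^2}}\Big)^{n-1},\qquad d=\lfloor r/C_1\rfloor. \tag{2}$$

**Bohr Sets:** The bound on $R(r)$ in (2) already matches [Sa]. To match the bound on $M(r,N)$ we need a counting version of Sanders's theorem. We prove one by the method of Kelley and Meka [KM], in the form given by Bloom and Sisask [BS]. No novelty is claimed for the method in this half of the paper.

Let $Q$ be a prime with $HN<Q\le2HN$, and put $G=\mathbb Z/Q\mathbb Z$. A solution modulo $Q$ with entries in $[1,N]$ is a solution in the integers. Convolutions on $G$ are unnormalized sums, and $\mu_X=1_X/|X|$.

Given $d\ge1$ characters $\gamma$ of $G$, the set $B$ of those $x$ with $|\gamma(x)-1|\le\rho$ for each of them is a *Bohr set* of *rank* $d$ and *radius* $\rho$. Changing the radius to $\tau\rho$ gives the Bohr set $B_\tau$. We use the following standard facts (see [SS]).

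* We have $B=-B$ and $B_\sigma+B_\tau\subseteq B_{\sigma+\tau}$. Also $|B|\ge(\rho/8)^dQ$ when $\rho\le2$.
* Call $B$ *regular* if $|B_{1+\tau}|=(1+O(d|\tau|))|B|$ whenever $d|\tau|$ is small, with the absolute constants fixed in [SS]. For every $B$, some $B_\tau$ with $\frac12\le\tau\le1$ is regular.
* If $B$ is regular and $t\in B_\tau$, then $B$ and $B+t$ differ in $O(d\tau)|B|$ elements.
* For an integer $a$ prime to $Q$, the set $a\cdot B=\{ax:x\in B\}$ is a Bohr set of the same rank and radius. It lies in $B_{|a|}$, it is regular if $B$ is, and $(a\cdot B)_\tau=a\cdot B_\tau$.

We quote one further result, a special case of Schoen and Sisask [SS, Theorem 5.4].

**Almost-Periodicity:** *Let $K\ge2$, and let $S$ be a regular Bohr set of rank $d$ and radius $\rho$. Let $X,Y,L\subseteq G$ be nonempty, with $|X+S|\le K|X|$ and $|Y|\le|L|\le K|Y|$. Then there is a regular Bohr set $S'\subseteq S$, of rank at most $d+O(\log^4K)$ and radius at least $\rho/(dK)^{O(1)}$, such that*
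$$\|\mu_X*\mu_Y*1_L*\mu_{S'}-\mu_X*\mu_Y*1_L\|_\infty\le0.001.$$

**Many Solutions or a Higher Density:** Fix a sufficiently small absolute constant $c_0>0$.

**Lemma 3:** *Let $0<\delta\le\frac12$, $\ell=\log(2/\delta)$ and $\kappa=c_0\delta/d$. Let $B,B'$ be regular Bohr sets of rank $d$ with $B'\subseteq B_\kappa$, and let $w\in B_\kappa$. Suppose that $A_1,A_2\subseteq B$ have densities $\alpha_1,\alpha_2\ge\delta$ in $B$, and that $Z\subseteq B'$ has density at least $\delta$ in $B'$. Then one of the following holds.*

(i) *At least $\delta^3|B||B'|/4$ triples $(x,y,z)\in A_1\times A_2\times Z$ satisfy $x+y+z=w$.*

(ii) *Some $A_j$ has density at least $1.03\,\alpha_j$ on a translate of a regular Bohr set $B''\subseteq B'$. The rank of $B''$ is at most $d+O(\ell^8)$, and its radius is at least $d^{-O(1)}e^{-O(\ell^2)}$ times that of $B'$.*

**Proof:** Put $f_j=\alpha_j^{-1}1_{A_j}-1_B$, and define
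$$h=\frac{f_1*f_2}{|B|},\qquad g_j(t)=\frac1{|B|}\sum_xf_j(x)f_j(x+t),\qquad F_j(t)=\frac{|A_j\cap(A_j-t)|}{\alpha_j^2|B|}.$$
For $t\in B_{2\kappa}$, expanding and using regularity gives
$$\Big|h(t)+1-\frac{1_{A_1}*1_{A_2}(t)}{\alpha_1\alpha_2|B|}\Big|\le0.001,\qquad |g_j(t)+1-F_j(t)|\le0.001, \tag{3}$$
since both errors are $O(d\kappa/\delta)=O(c_0)$.

Suppose that (i) fails. Then $1_{A_1}*1_{A_2}(w-z)\le\alpha_1\alpha_2|B|/2$ for at least half of the $z\in Z$. For these $z$ we have $|h(w-z)|\ge1/3$. Choose an even integer $p\ge30$ with $(4/3)^p\ge4/\delta$ and $p=O(\ell)$. Then
$$\mathbb E_{z\in B'}\,h(w-z)^p\ge\tfrac{\delta}{2}\,3^{-p}\ge2\cdot4^{-p}.$$

Starting from $B'$, shrink the radius three times, each time by a factor in $[c_0/(2d),\,c_0/d]$, to obtain regular Bohr sets $S_1\supseteq S_2\supseteq S_3$. Put
$$\nu=\mu_{S_1}*\mu_{S_1}*\mu_{S_2}*\mu_{S_2}.$$
This probability measure is symmetric, is supported on $B'_{4c_0/d}$, and has nonnegative Fourier transform. By regularity, $\mu_{B'}\le2\mu_{B'_{1+4c_0/d}}*\nu$. So for some $u_0\in G$,
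$$\mathbb E_{t\sim\nu}\,h(u_0+t)^p\ge4^{-p}.$$

The Fourier transforms of $h$ and $g_j$ are $\hat f_1\hat f_2/|B|$ and $|\hat f_j|^2/|B|$. Expand the $p$th power over $p$-tuples of characters. Since $\hat\nu\ge0$, the Cauchy–Schwarz inequality gives
$$\mathbb E_{t\sim\nu}\,h(u_0+t)^p\le(\mathbb E_\nu g_1^p)^{1/2}(\mathbb E_\nu g_2^p)^{1/2}.$$
The same expansion shows that $\mathbb E_\nu g_j^k\ge0$ for all integers $k\ge0$.

Fix $j$ with $\mathbb E_\nu g_j^p\ge4^{-p}$, and drop the subscript from $A_j,\alpha_j,g_j,F_j$. With $P=8p$,
$$\mathbb E_\nu(1+g)^P\ge\binom{8p}{p}4^{-p}\ge2^p>1.09^P.$$
By (3) and the triangle inequality in $L^P(\nu)$, we get $\mathbb E_\nu F^P\ge1.08^P$. Hence for some $u\in G$,
$$\mathbb E_{x\in S_2,\,y\in S_1}F(u+x+y)^P\ge1.08^P. \tag{4}$$

For $\sigma\in G^P$ define
$$X_\sigma=\{x\in S_2:\sigma_i-x\in A\text{ for all }i\},\qquad Y_\sigma=\{y\in S_1:\sigma_i+u+y\in A\text{ for all }i\}.$$
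Let $\xi_\sigma$ and $\eta_\sigma$ be their densities in $S_2$ and $S_1$. A pair $(x,y)$ lies in $X_\sigma\times Y_\sigma$ for exactly $(\alpha^2|B|F(u+x+y))^P$ choices of $\sigma$. Using (4), we find
$$\sum_\sigma\xi_\sigma\eta_\sigma\ge(1.08\,\alpha^2|B|)^P,\qquad\sum_\sigma\xi_\sigma=\sum_\sigma\eta_\sigma=(\alpha|B|)^P.$$

The terms with $\min(\xi_\sigma,\eta_\sigma)<\alpha^P/4$ contribute at most $\frac12(\alpha^2|B|)^P$ to the first sum. The pairs with $F(u+x+y)<1.04$ contribute at most $(1.04\,\alpha^2|B|)^P$. Also $2(1.04/1.08)^P<0.001$, because $P\ge240$. So there is a $\sigma$ with $\xi_\sigma,\eta_\sigma\ge\alpha^P/4$ for which a proportion at least $0.999$ of the pairs in $X_\sigma\times Y_\sigma$ have their sum in
$$L=\{t\in S_1+S_2:F(u+t)\ge1.04\}.$$

Put $X=X_\sigma$. Let $Y$ consist of the $\lceil|Y_\sigma|/2\rceil$ elements of $Y_\sigma$ that lie in the most such pairs, so that the proportion does not decrease. Since $|L|\ge0.999|Y_\sigma|$, we have $|Y|\le|L|$. Regularity gives $|L|\le2|S_1|$ and $|X+S_3|\le2|S_2|$.

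Almost-periodicity therefore applies to $X,Y,-L$ and $S_3$, with $K=16\alpha^{-P}=e^{O(\ell^2)}$. It gives a regular Bohr set $B''\subseteq S_3$ with the required rank and radius. Evaluating the convolutions at $0$ shows that $x+y+t\in L$ for a proportion at least $0.998$ of the triples in $X\times Y\times B''$. Since $0.998\cdot1.04>1.03$, some $v\in G$ satisfies
$$1.03\le\mathbb E_{t\in B''}F(v+t)=\frac1\alpha\,\mathbb E_{a\in A}\frac{|A\cap(a+v+B'')|}{|B''|}.$$
This proves (ii). $\square$

**Running Through the Colors:** We now apply Lemma 3 repeatedly, keeping track of one density for each color.

**Lemma 4:** *Let* (E) *be regular, with $s\ne0$. There is a constant $C$ such that, for $r\ge2$ and $N\ge\exp(Cr^2\log^{12}r)$,*
$$M(r,N)\ge\exp(-Cr^2\log^{12}r)\,N^{n-1}.$$

**Proof:** Reorder the variables so that $a_1+\dots+a_m=0$, where $2\le m<n$. Fix an $r$-coloring of $[1,N]$, and put $\delta=1/(5r)$. For a color class $A$ and a Bohr set $B$, let $D(A,B)$ be the largest density of $A$ on a translate of $B$.

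Suppose that $B$ is regular of rank $d$, and put $\kappa=c_0\delta/d$. Let $T\subseteq B_\kappa$ be a Bohr set, and let the translate $u_0+B$ attain $D(A,B)$. Regularity gives
$$D(A,T)\ge\mathbb E_{u\in u_0+B}\frac{|A\cap(u+T)|}{|T|}\ge D(A,B)-\frac\delta{1000}. \tag{5}$$
Call a regular Bohr set $T\subseteq B_\kappa$ a *gain* for $A$ if
$$D(A,T)\ge1.003\,\max\Big(D(A,B),\frac1{4r}\Big).$$

Start with a regular Bohr set of rank one and constant radius inside $[-N,N]$. In each round we either find many solutions and stop, or replace the current Bohr set $B$ by a gain for some color.

To carry out a round, choose regular Bohr sets $U=B_\tau$ and $V=U_{\tau'}$ with
$$\frac{\kappa}{2H^2}\le\tau\le\frac\kappa{H^2},\qquad\frac\kappa{2H}\le\tau'\le\frac\kappa H.$$
Put $T_1=a_2\cdot U$, $T_2=a_1\cdot U$ and $T_3=a_1a_2\cdot V$. All three lie in $B_\kappa\subseteq[-N,N]$. We check below that $|T_3|\ge3$. At least a third of the symmetric set $T_3$ is then positive, so some color class $A$ has density at least $1/(3r)$ in $T_3$. Put $\alpha=D(A,B)$.

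If some $T_j$ is a gain for $A$, the round is over. Otherwise $\alpha>1/(4r)$, since $T_3$ is not a gain, and $D(A,T_j)<1.003\,\alpha$ for each $j$. By (5), there is a $u$ for which the densities of $A$ on $u+T_1$, $u+T_2$ and $u+T_3$ add up to at least $2.997\alpha$. Each of them is therefore at least $0.991\alpha\ge\delta$.

Choose $x_i\in A\cap(u+T_3)$ for $3\le i\le m$, and $x_i\in A\cap T_3$ for $m<i<n$. There are at least $(\delta|T_3|)^{n-3}$ choices. As $a_1+\dots+a_m=0$, equation (E) becomes
$$a_1(x_1-u)+a_2(x_2-u)+a_nx_n=w,$$
where
$$w=-\sum_{3\le i\le m}a_i(x_i-u)-\sum_{m<i<n}a_ix_i.$$
Put $B^*=a_1a_2\cdot U$ and $B'=a_n\cdot T_3$. Since $H\tau'\le\kappa$, we have $w\in B^*_\kappa$ and $B'\subseteq B^*_\kappa$. Apply Lemma 3 to $B^*$ and $B'$, with
$$A_j=a_j\cdot\big((A-u)\cap T_j\big)\quad(j=1,2),\qquad Z=a_n\cdot(A\cap T_3).$$

If (i) holds for every choice, then $A$ contains at least
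$$\tfrac14\,\delta^n|T_3|^{n-1} \tag{6}$$
solutions, and we stop. Otherwise (ii) holds for some choice. Let $T=a_j^{-1}\cdot B''$, with the inverse taken modulo $Q$. Then
$$T\subseteq a_na_{3-j}\cdot V\subseteq B_\kappa,\qquad D(A,T)\ge1.03\cdot0.991\,\alpha>1.003\,\alpha.$$
So $T$ is a gain for $A$, and the round is complete.

It remains to count the rounds. After a gain $T$ for $A$, every later Bohr set $T'$ of the process lies in $T_\kappa$, where $\kappa$ is computed from the rank of $T$. One application of (5) gives $D(A,T')\ge0.999\,D(A,T)$. Thus the densities reached at successive gains for one color grow by a factor of at least $1.003\cdot0.999>1.001$. They lie in $[1/(4r),1]$, so each color has $O(\log r)$ gains, and there are $O(r\log r)$ rounds.

The rank is therefore always $O(r\log^9r)$. Each round multiplies the radius by at least $\exp(-O(\log^2r))$, so all radii are at least $\exp(-O(r\log^3r))$. Consequently
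$$|T_3|\ge\exp(-O(r^2\log^{12}r))\,Q$$
in every round. For $C$ large this gives $|T_3|\ge3$, and (6) proves the lemma. $\square$

**The Answer:** Combining (2) with Lemma 4 gives the following.

**Theorem:** *Let* (E) *be a regular equation satisfying* (A) *or* (P). *There are constants $c,C>0$ such that, for all $r\ge C$,*
$$\exp(cr^2)\le R(r)\le\exp(Cr^2\log^{12}r).$$
*Moreover, for all $N\ge\exp(Cr^2\log^{12}r)$,*
$$\exp(-Cr^2\log^{12}r)\le\frac{M(r,N)}{N^{n-1}}\le\exp(-cr^2).$$

A regular equation in three variables with $s\ne0$ can be written as $a(x-y)=bz$, where $a$ and $b$ are coprime positive integers. If $a\ge2$, then (P) holds for any prime dividing $a$. If $a=1$ and $b\ge3$, then (A) holds. This proves:

**Corollary:** *For coprime positive integers $(a,b)\ne(1,1),(1,2)$, the equation $a(x-y)=bz$ has $R(r)=\exp(r^{2+o(1)})$.*

Schur's equation, with its factorial bound, is thus exceptional among equations in three variables.

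**Passing to Systems:** The coloring by length applies to many systems of equations. Their Rado numbers are defined in the same way.

**Theorem (systems):** *Suppose that a finite homogeneous linear system with integer coefficients has no solution in unit vectors of any Euclidean space. Then $R(r)\ge\exp(cr^2)$ for some $c>0$ and all large $r$.*

**Proof:** Some equation of the system has coefficient sum $s\ne0$, since otherwise equal unit vectors would solve it. Let $H$ be the largest value of $\sum|a_i|$ over the equations. Lemma 1 holds with the same proof: the argument for the outer colors uses the equation with sum $s$, and the digit argument applies to each equation separately.

There is a $\lambda>1$ such that no vector solution, in any dimension, has all its lengths in $[1,\lambda]$. Indeed, the $n$ vectors of a solution can be placed isometrically in $\mathbb R^n$. If there were no such $\lambda$, compactness would give a solution in unit vectors. So the coloring by $\lfloor\log_\lambda|v|\rfloor$ has no monochromatic solution, and we finish as in (2). $\square$

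Brauer's configuration $\{x,\,x+y,\,x+2y,\,y\}$ satisfies the hypothesis, because
$$|x|^2+|x+2y|^2=2|x+y|^2+2|y|^2.$$
So does Folkman's configuration of all nonempty subset sums of three numbers, because
$$|x+y+z|^2+|x|^2+|y|^2+|z|^2=|x+y|^2+|y+z|^2+|x+z|^2.$$
The $r$-color numbers of both configurations, and of their longer versions, are therefore at least $\exp(cr^2)$. For upper bounds on Brauer's configuration see [CP].

**Note:** We do not determine the exponent for $x-y=2z$, or for general equations satisfying neither (A) nor (P). Nor do we decide whether the Schur numbers themselves grow faster than exponentially.

The ingredients of the colorings are classical. Coloring by arcs goes back to Rado [R] and Straus [St], and the leading digit coloring in Lemma 2 is Rado's. Carry-free digit vectors sorted by length appear in Behrend's construction [B]. What is new here is their combination: each dimension costs a bounded number of colors, paid once, and afterwards a bounded number of colors shrinks the box in all $d$ dimensions simultaneously.
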